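\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thmIntro}{Theorem}
\numberwithin{equation}{section}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{problem}[equation]{Problem}
\newtheorem{question}[equation]{Question}
\newtheorem{definition}[equation]{Definition}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\cork}{corank}
\DeclareMathOperator{\asdim}{asdim}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\diam}{diam}
\newcommand{\uasdim}{\overline{\asdim}}
\newcommand{\bdry}{\partial_\infty}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\cU}{\mathcal U}

\title[Regular maps and subexponential factors]{Sharp obstructions to regular maps into products with a subexponential factor}
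\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Z$ be a bounded degree graph of subexponential growth. We determine exactly when $\HH^n$ admits a regular map (or a coarse embedding) into a product of real hyperbolic spaces, $3$-regular trees and $Z$. In particular there is no regular map $\HH^2\to T_3\times Z$, as conjectured by Hume, Mackay and Tessera. The obstruction applies to every hyperbolic group. We also show that a regular map $S\to Y\times Z$, where $S$ and $Y$ are symmetric spaces of non-compact type, forces $\rk S\le\rk Y$ and $\cork S\le \cork Y$. The first inequality answers a question of Bensaid. Finally, we prove one and disprove another of the conjectures of Hume, Mackay and Tessera on covers with controlled growth.
\end{abstract}

\maketitle

\section{Introduction}

A map between metric spaces of bounded geometry is \emph{regular} if it is coarsely Lipschitz and the preimage of each unit ball is covered by a uniformly bounded number of unit balls \cite{BST}. Among graphs of bounded degree, examples include quasi-isometric embeddings, coarse embeddings and inclusions of subgraphs. Regular maps may distort distances severely and need not extend to boundaries, so few of the tools of quasi-isometric rigidity apply to them.

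Throughout, graphs are connected and of bounded degree, and $T_3$ is the $3$-regular tree. The letter $Z$ always denotes a graph of \emph{subexponential growth}, meaning $\sup_z|B(z,r)|=e^{o(r)}$. Symmetric spaces are of non-compact type, or a point; a Euclidean factor in a target can be absorbed into $Z$. We write $\cork Y=\dim Y-\rk Y$.

\subsection{Non-embedding results}
Hume, Mackay and Tessera posed the following problem \cite[Problem 1.1]{HMT}.

\begin{problem}\label{prob}
For products of symmetric spaces and trees, show that an obstruction to regular maps survives when the target is multiplied by $Z$.
\end{problem}

They proved that there is no regular map $\HH^2\to T_3\times Z$ if $Z$ has polynomial growth, and no quasi-isometric embedding for general $Z$. They conjectured that the first statement holds for general $Z$. They also raised the problem of excluding regular maps $\HH^n\to\HH^{n-k}\times T_3^k$. Our main result settles both points.

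\begin{thmIntro}\label{thm:main}
Let $X$ be a hyperbolic graph, $Y$ a symmetric space and $W$ any graph. If there is a regular map $X\to Y\times W\times Z$, then
\[
\dim\bdry X\le\cork Y+\max\{\asdim W-1,\,0\}.
\]
\end{thmIntro}

The bound is attained in the two basic families of examples.

\begin{corollary}\label{cor:Hn}
Let $n,m_1,\dots,m_q\ge2$ and $q,\ell\ge0$. There is a regular map
\[
\HH^n\to\HH^{m_1}\times\dots\times\HH^{m_q}\times T_3^\ell\times Z
\]
if and only if $n\le\sum_i(m_i-1)+\max\{\ell,1\}$. When this inequality holds, there is a quasi-isometric embedding which is constant in the $Z$-coordinate.
\end{corollary}

\begin{corollary}\label{cor:groups}
A non-elementary hyperbolic group $G$ admits a regular map to $T_3^\ell\times Z$ if and only if $\ell\ge\dim\bdry G+1$.
\end{corollary}

For instance, there are no regular maps $\HH^n\to T_3^{n-1}\times Z$ or $\HH^3\to\HH^2\times T_3\times Z$. Our second result concerns sources of higher rank.

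\begin{thmIntro}\label{thm:rank}
Let $S$ and $Y$ be symmetric spaces, $W$ a graph and $j\ge0$. If there is a regular map $S\times T_3^j\to Y\times W\times Z$, then
\begin{align}
\rk S+j&\le\rk Y+\asdim W,\label{eq:rank}\\
\cork S+j&\le\cork Y+\asdim W.\label{eq:corank}
\end{align}
\end{thmIntro}

Inequality \eqref{eq:rank} answers \cite[Question 6.2]{Ben} affirmatively. It also excludes regular maps $T_3^3\to\HH^3\times\HH^3$, a case left open in \cite{HMT}. Inequality \eqref{eq:corank} is \cite[Theorem 3]{HMT} when $Y$ is a product of real hyperbolic spaces and $W$ is a product of trees.

\begin{corollary}\label{cor:trees}
There is a regular map $T_3^k\to Y\times T_3^\ell\times Z$ if and only if $k\le\rk Y+\ell$.
\end{corollary}

\subsection{The invariants}
We recall two invariants from \cite{HMT}. A cover has \emph{$r$-multiplicity} at most $k$ if every $r$-ball meets at most $k$ of its members. One writes $\asdim_{\poly(d)}X\le\ell$ if, for every $r$, there is a cover of $r$-multiplicity at most $\ell+1$ whose members have uniform growth $O(t^d)$.

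For a member $U$, put $N_s^0(U)=U$, and let $N_s^{i+1}(U)$ be the union of the members meeting the closed $s$-neighbourhood of $N_s^i(U)$. One writes $\uasdim_{\poly(d)}X\le\ell$ if the covers can be chosen so that, for each $i$ and $s$, the sets $N^i_s(U)$ also have uniform growth $O(t^d)$.

\begin{thmIntro}\label{thm:uasdim}
If $X$ is a hyperbolic graph with $\dim\bdry X\ge1$, then $\uasdim_{\poly(d)}X\ge\dim\bdry X+1$ for every $d$. Hence $\uasdim_{\poly(d)}X=\dim X$ for every rank one symmetric space $X$.
\end{thmIntro}

The last assertion is conjectured in \cite[\S1.4]{HMT} and proved there for $\HH^2$. That paper also shows that $\asdim_{\poly(d)}\HH^d\le d-1$, and conjectures that growth $o(t^d)$ cannot be achieved. This conjecture fails for every $d\ge3$.

\begin{thmIntro}\label{thm:linear}
For every $d\ge3$ we have $\asdim_{\poly(1)}\HH^d=d-1$.
\end{thmIntro}

In particular, the route to excluding $\HH^n\to\HH^{n-k}\times T_3^k$ suggested in \cite{HMT}, which goes through that conjecture, is not available.

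\subsection{Comparison with earlier work}
For quasi-isometric embeddings and $Z=\R^k$, the obstruction in Corollary~\ref{cor:groups} is due to Buyalo and Schroeder \cite{BuS2}. For regular maps, the lower bound from \cite[Theorem 7]{HMT} is $\ell\ge\dim\bdry G$.

Bensaid proved that rank is monotone under coarse embeddings, with a loss of one if a nilpotent factor is added to the target \cite{Ben}. Hume excluded regular maps from $T_3^k$ to $H\times(\HH^2)^{k-2}\times D$, for $H$ hyperbolic and $D$ doubling \cite{Hume}. Hagen and Sisto bound the number of trees in a product which coarsely embeds in a hierarchically hyperbolic space \cite{HaS}.

Several of our ingredients come from these sources. The projection of a symmetric space along its flats is taken from \cite{BuS1}, and the thinness of subexponential subsets of hyperbolic spaces goes back to \cite{BuS2}. The search for iterated combs, and the use of exponentially distorted subsets, follow \cite{HMT}. The combs there are found by planar topology. We find them with a degree, which works in all dimensions and inside the preimage of a single flat. We then count their points, which deals with every subexponential $Z$.

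The proof of \eqref{eq:rank} combines the Hex theorem with the familiar fact that most directions in a tree cannot be compressed (cf.\ \cite{HuS,HaS}). The rays in the proof of Theorem~\ref{thm:linear} are in the spirit of Block and Weinberger \cite{BW}.

\subsection{Questions}
Corollaries \ref{cor:Hn}, \ref{cor:groups} and \ref{cor:trees} solve Problem~\ref{prob} for the spaces in their statements. We do not solve it for arbitrary products. The simplest cases we cannot decide are these.

\begin{question}
Is there a regular map $\HH^2\times\HH^2\to T_3^3\times Z$, or $\HH^3\times\HH^3\to\HH^4\times\HH^2\times Z$, for some $Z$?
\end{question}

We also leave open the conjecture of \cite{HMT} that $\asdim_{\poly}$ of every symmetric space equals its corank.

\subsection{Plan of paper}
Section~\ref{sec:prelim} sets up continuous models of regular maps, and a degree. Section~\ref{sec:hyp} proves Theorems \ref{thm:main} and \ref{thm:uasdim}, Section~\ref{sec:rank} proves Theorem~\ref{thm:rank}, and Section~\ref{sec:linear} proves Theorem~\ref{thm:linear}.

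\section{Continuous models and degree}\label{sec:prelim}

We write $[A]_r$ for the closed $r$-neighbourhood of $A$. The \emph{$r$-components} of a set are the classes of points joined by chains in the set with steps at most $r$. Euclidean spaces carry the sup norm.

\subsection{Flats and covers}
Let $Y$ be a symmetric space of corank $c$. By the Iwasawa decomposition, $(n,a)\mapsto na\cdot o$ is a diffeomorphism $N\times A\to Y$. Here $A\cong\R^{\rk Y}$, and $N$ is a simply connected nilpotent group which we identify with $\R^c$. The projection $Y\to A$ is Lipschitz. The fibres of the projection $Y\to N$ are the flats $F_u=uA\cdot o$.

Let $X$ be a graph, $\varphi:X\to Y$ a Lipschitz map, and $\cU$ a cover of $X$ of $r_0$-multiplicity at most $\ell+1$, where $r_0\ge1$. Two members are \emph{one step apart} if their distance is at most $2r_0$. Let $U^{[R]}$ be the union of the members within $R$ steps of $U$, and put
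\[
X(u,U,R)=U^{[R]}\cap\varphi^{-1}([F_u]_R)\qquad(u\in\R^c,\ U\in\cU).
\]

\begin{lemma}\label{lem:count}
Suppose that $(\varphi,\psi,\zeta):X\to Y\times W\times Z$ is regular and that $\asdim W\le\ell$. For every $r_0$ there are a cover $\cU$ as above, a constant $B$ and a non-decreasing subexponential function $g$ such that
\[
|X(u,U,R)\cap B(x,r)|\le B^Rg(r)\quad\text{for all }u,U,x,r\text{ and all }R\ge1.
\]
\end{lemma}

\begin{proof}
Let $\cU$ be the preimage under $\psi$ of a uniformly bounded cover of $W$ with $r_1$-multiplicity at most $\ell+1$, for $r_1$ large. Then $\psi(U^{[R]})$ has diameter $O(R)$, so it has $e^{O(R)}$ points. The part of $[F_u]_R$ in a ball of radius $O(r)$ is covered by $e^{O(R)}(1+r)^{\rk Y}$ unit balls. Finally, $\zeta(B(x,r))$ has $e^{o(r)}$ points. Multiply these bounds and use regularity.
\end{proof}

\subsection{Continuous models}\label{sec:models}
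Let $(\Omega,\rho)$ be a metric space and $\gamma:\Omega\to X$ a coarsely Lipschitz map. Take $r_0$ so large that $\rho(p,p')\le3$ implies $d(\gamma p,\gamma p')\le r_0$.

A partition of unity and centres of mass in $Y$ give a continuous map $\tilde\varphi:\Omega\to Y$ at bounded distance from $\varphi\circ\gamma$. Let $P:\Omega\to\R^c$ be its $N$-coordinate. Next put
\[
q_U(p)=\max\{0,\,2-\rho(p,\gamma^{-1}U)\},\qquad Q_U=q_U\Big/\sum_{U'\in\cU}q_{U'}.
\]
Every unit ball meets at most $\ell+1$ of the sets $\{q_U>0\}$, and the denominator is at least $2$. So the functions $Q_U$ are uniformly Lipschitz. They are the barycentric coordinates of a map $Q:\Omega\to K$ to a simplicial complex of dimension at most $\ell$, and $Q$ sends compact sets into finite subcomplexes. We set
\[
\Phi=(P,Q):\Omega\to\R^c\times K,\qquad\Omega(u,U,R)=\gamma^{-1}X(u,U,R).
\]

\begin{lemma}\label{lem:model}
There are a non-decreasing function $R(\cdot)\ge1$ and, for each compact $\Omega_0\subset\Omega$, a number $\eta(\Omega_0)>0$ with the following properties. Suppose that $\rho(p,p')\le r$ and $Q_U(p')>0$.
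\begin{enumerate}
\item Every $U'$ with $Q_{U'}(p)>0$ is within $R(r)$ steps of $U$.
\item If $p\in\Omega_0$ and $|P(p)-u|\le\eta(\Omega_0)$, then $p\in\Omega(u,U,R(r))$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), the sets $U$ and $U'$ are joined by a path in $X$ of length $O(r+1)$, and members containing consecutive vertices are one step apart. Applying (1) to a member containing $\gamma p$ gives $\gamma p\in U^{[R(r)]}$. Since $\tilde\varphi(\Omega_0)$ is compact, we can choose $\eta(\Omega_0)$ so that the hypothesis of (2) gives $d(\tilde\varphi(p),F_u)\le1$. Then (2) holds after enlarging $R(\cdot)$.
\end{proof}

\subsection{Degree}\label{sec:degree}
Let $E$ be a compact metric space of finite dimension $m\ge1$. We use \v Cech cohomology with integer coefficients. By Alexandrov's characterisation of dimension and Hopf's extension theorem \cite[Chapters VI and VIII]{HW}, there is a continuous map $h_0:E\to[-2,2]^m$ with the following property. If $V=h_0^{-1}((-2,2)^m)$, then the generator of $H^m_c((-2,2)^m)$ pulls back to a non-zero element of $H^m_c(V)$. We fix $h_0$ and $V$.

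Let $h$ be a continuous map from an open subset of $V$ to $\R^m$, and let $\Gamma$ be a compact, relatively open subset of $h^{-1}(y)$. Choose an open set $O\subset V$ with $O\cap h^{-1}(y)=\Gamma$. Define $\deg(h,\Gamma)$ as the image of the generator under
\[
H^m(\R^m,\R^m\setminus\{y\})\to H^m(O,O\setminus\Gamma)\to H^m_c(V).
\]
Thus $\deg(h_0,h_0^{-1}(0))\ne0$. When $V$ is a connected oriented manifold, this is the Brouwer degree. The following properties are the usual consequences of excision and homotopy invariance.
\begin{itemize}
\item The degree is additive in $\Gamma$ and depends only on $h$ near $\Gamma$. An affine change of coordinates in $\R^m$ affects only its sign.
\item Let $H$ be a continuous map from an open subset of $V\times[a,b]$ to $\R^m$, and let $\tilde\Gamma$ be a compact, relatively open subset of $H^{-1}(y)$. Then the slices of $\tilde\Gamma$ at $a$ and at $b$ have the same degree.
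\end{itemize}
If $m=c+\ell$ and $\sigma$ is an open $\ell$-simplex of $K$, then $\R^c\times\sigma$ is an affine chart of $\R^c\times K$. So the degree is also defined, up to sign, for maps to $\R^c\times K$ over points of $\R^c\times\sigma$.

\section{Regular maps from hyperbolic spaces}\label{sec:hyp}

Theorems \ref{thm:main} and \ref{thm:uasdim} both follow from the next statement.

\begin{proposition}\label{prop:comb}
Let $X$ be a hyperbolic graph with base vertex $x_0$. There is an $r_0$ with the following property. Let $\varphi:X\to Y$ be a Lipschitz map to a symmetric space of corank $c$, and suppose that $\dim\bdry X=c+\ell$ with $\ell\ge1$. Let $\cU$ be a cover of $X$ of $r_0$-multiplicity at most $\ell+1$. Assume that, for each fixed $R$, the sets $X(u,U,R)$ have uniformly subexponential growth. Then there are $u$, $U$ and $C$ such that
\[
|X(u,U,Cn)\cap B(x_0,Cj)|\ge\binom jn\qquad\text{for all }j\ge n\ge1.
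\]
\end{proposition}

The idea is to follow a fibre of $\Phi$ towards the boundary. At each scale we may either stay in the same fibre, or move sideways to another fibre over almost the same flat, at the cost of boundedly many steps in $\cU$.

Let $E=\bdry X$, with a visual metric $d(\xi,\xi')\asymp e^{-\varepsilon(\xi|\xi')}$. This space is compact, and it has finite dimension by \cite[Theorem 9.2]{BoS}. Put $m=\dim E=c+\ell$. Give $\Omega=E\times[0,\infty)$ the cone metric of \cite[\S7]{BoS}:
\[
\rho\big((\xi,t),(\xi',t')\big)=2\log\big(d(\xi,\xi')+e^{-\min\{t,t'\}}\big)+t+t'.
\]
Choose a geodesic ray from $x_0$ to each $\xi$, and let $\gamma(\xi,t)$ be its vertex at distance $\lfloor t/\varepsilon\rfloor$ from $x_0$. Then $\rho(p,p')=\varepsilon\,d(\gamma p,\gamma p')+O(1)$. In particular, there is a constant $C_0$ such that
\begin{equation}\label{eq:fibre}
\gamma(\xi,t)=\gamma(\xi',t')\quad\Longrightarrow\quad d(\xi,\xi')\le C_0e^{-\min\{t,t'\}}.
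\end{equation}
We take $r_0$ and $\Phi=(P,Q)$ from \S\ref{sec:models}, and $V\subset E$ from \S\ref{sec:degree}. We write $\Phi_t=\Phi(\cdot,t)$, $\eta(t)=\eta(E\times[0,t])$ and $R_1=R(0)$.

\subsection*{Step 1: Fibres are thin}

\begin{lemma}\label{lem:cover}
For each $R$ there is $C_R$ such that the following holds for all $u,U$, all $\xi_0\in E$, all $t,i\ge0$ and all $D\ge1$. The set
\[
\{\xi\in B(\xi_0,De^{-t}):(\xi,s)\in\Omega(u,U,R)\text{ for some }s\in[t+i,t+i+1]\}
\]
is covered by at most $C_RD^{1/8}e^{i/2}$ sets of diameter at most $C_Re^{-t-i}$.
\end{lemma}

\begin{proof}
The points $(\xi,s)$ in question lie within distance $2\log(2D)+i+1$ of $(\xi_0,t)$. By subexponential growth, $\gamma$ takes $O(D^{1/8}e^{i/2})$ values on them. Now apply \eqref{eq:fibre}.
\end{proof}

\begin{lemma}\label{lem:thin}
There is $M\ge\max\{2,C_0\}$ such that, for all $u,U,t,\xi_0$:
\begin{enumerate}
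\item every $Me^{-t}$-component of $\{\xi:(\xi,t)\in\Omega(u,U,R_1)\}$ has diameter at most $M^2e^{-t}$;
\item the set of $\xi\in B(\xi_0,2M^2e^{-t})$ such that $(\xi,s)\in\Omega(u,U,R_1)$ for some $s\ge t$ is covered by countably many sets whose diameters sum to at most $\frac14Me^{-t}$.
\end{enumerate}
\end{lemma}

\begin{proof}
If (1) fails, some chain with steps at most $Me^{-t}$ starts at a point $\xi_0$ and leaves $B(\xi_0,\frac12M^2e^{-t})$. Stop it at its first exit. The distances from its points to $\xi_0$ are $Me^{-t}$-dense in $[0,\frac12M^2e^{-t}]$. By Lemma~\ref{lem:cover}, they lie in $O(M^{1/4})$ intervals of length $O(e^{-t})$. Hence $M^2=O(M^{5/4})$, which is false for large $M$.

For (2), sum the bound of Lemma~\ref{lem:cover} over $i=0,1,2,\dots$. The total is $O(M^{1/4})e^{-t}$.
\end{proof}

\subsection*{Step 2: Detecting clusters}

\begin{definition}
Let $\sigma$ be an open $\ell$-simplex of $K$, and let $w\in\R^c\times\sigma$. A \emph{cluster at time $t$ over $w$} is a compact set $\Gamma\subset V\cap\Phi_t^{-1}(w)$ such that
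\[
\diam\Gamma\le M^2e^{-t},\qquad d(\Gamma,\Phi_t^{-1}(w)\setminus\Gamma)\ge Me^{-t},\qquad\deg(\Phi_t,\Gamma)\ne0.
\]
The \emph{labels} of the cluster are the vertices of $\sigma$; they are members of $\cU$.
\end{definition}

\begin{lemma}\label{lem:detect}
Let $h:E\to\R^m$ be continuous, and suppose that $|h(\xi)-h(\xi')|<\frac12$ whenever $\Phi_t(\xi)=\Phi_t(\xi')$ and $d(\xi,\xi')\le M^2e^{-t}$. Let $\Theta\subset V\cap\{|h|\le1\}$ be at distance greater than $M^2e^{-t}$ from $\{|h|\le1\}\setminus\Theta$. If $\deg(h,\Theta\cap h^{-1}(0))\ne0$, then $\Theta$ contains a cluster at time $t$.
\end{lemma}

\begin{proof}
The image of $\Phi_t$ lies in $\R^c\times K_0$ for a finite subcomplex $K_0$. Triangulate $\R^c\times K_0$ compatibly with the product cells, so finely that:
\begin{itemize}
\item each open vertex star lies in $B(u,\eta(t))\times\{Q_U>0\}$ for some $u,U$;
\item $|h(\xi)-h(\xi')|<\frac12$ whenever $d(\xi,\xi')\le M^2e^{-t}$ and $\Phi_t(\xi),\Phi_t(\xi')$ lie in a common open star.
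\end{itemize}
The second condition can be arranged by compactness of $E\times E$.

Split the preimage under $\Phi_t$ of each open star into its $Me^{-t}$-components. This gives a finite open cover $\{V_i\}$ of $E$ of multiplicity at most $m+1$. By Lemmas \ref{lem:model} and \ref{lem:thin}, we have $\diam V_i\le M^2e^{-t}$. Let $L$ be the nerve of this cover. The barycentric coordinates of $\Phi_t$, restricted to the sets $V_i$, define a continuous map $\pi:E\to L$. It satisfies $\Phi_t=\iota\circ\pi$, where $\iota$ is simplicial and injective on each simplex.

Choose points $y_i\in\R^m$ at distance less than $1$ from every point of $h(V_i)$, and let $\theta:L\to\R^m$ be the affine extension of $i\mapsto y_i$. For a generic choice, $\theta^{-1}(0)$ consists of finitely many interior points of $m$-simplices, and $\theta$ is injective on each of these simplices.

Since $|\theta\pi-h|<1$, the zeros of the linear homotopy from $h$ to $\theta\pi$ lie in $\{|h|\le1\}$, and $\Theta$ is open and closed in this set. Therefore $\deg(\theta\pi,\Theta\cap(\theta\pi)^{-1}(0))\ne0$. For $z\in\theta^{-1}(0)$, the set $\pi^{-1}(z)$ has diameter at most $M^2e^{-t}$, so it is either contained in $\Theta$ or disjoint from it. By additivity, some $\Gamma=\pi^{-1}(z)\subset\Theta$ has $\deg(\theta\pi,\Gamma)\ne0$.

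The point $w=\iota(z)$ is interior to an $m$-simplex, so it lies over an open $\ell$-simplex of $K$. Near $\Gamma$, the maps $\theta\pi$ and $\Phi_t$ differ by an affine isomorphism, so $\deg(\Phi_t,\Gamma)\ne0$. Finally, a point of $\Phi_t^{-1}(w)\setminus\Gamma$ lies in a different component from $\Gamma$ for at least one of the stars containing $w$. It is therefore at distance at least $Me^{-t}$ from $\Gamma$.
\end{proof}

\subsection*{Step 3: Clusters branch}

\begin{lemma}\label{lem:branch}
There are $k\ge1$ and $R_2$ with the following property. Let $\Gamma$ be a cluster at time $t$ over $w=(u,v)$ with $[\Gamma]_{Me^{-t}}\subset V$, and let $\eta>0$. Then $[\Gamma]_{Me^{-t}}$ contains two clusters $\Gamma',\Gamma''$ at time $s=t+k$ such that:
\begin{enumerate}
\item $\Gamma'$ lies over $w$;
\item $\Gamma''$ lies over a point $(u'',v'')$ with $|u''-u|\le\eta$, and its labels are within $R_2$ steps of the labels of $\Gamma$;
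\item $d(\Gamma',\Gamma'')\ge9M^2e^{-s}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $a=1/(4\ell+4)$. Since the functions $Q_U$ are uniformly Lipschitz, there is $k_1\ge1$ such that, for all $U$ and all $s\ge k_1$,
\begin{equation}\label{eq:lag}
d(\xi,\xi')\le10M^2e^{-s}\ \Longrightarrow\ |Q_U(\xi,s-k_1)-Q_U(\xi',s-k_1)|<\tfrac a{10}.
\end{equation}
Put $R_2=R(k_1)$. The constant $k\ge k_1$ will be chosen below. Let $U_0,\dots,U_\ell$ be the labels of $\Gamma$, and let $\sigma$ be the open simplex they span. We may assume that $\eta\le\eta(s)$.

\smallskip\noindent\emph{Choosing a neighbourhood of $\Gamma$.}
We claim that some $r\in(0,\frac12Me^{-t})$ satisfies the following.
\begin{itemize}
\item[(a)] If $s'\ge t$ and $\Phi(\xi,s')=w$, then $d(\xi,\Gamma)\ne r$.
\item[(b)] If $(\xi,s)\in\Omega(u,U_1,R_2)$, then $|d(\xi,\Gamma)-r|>2M^2e^{-s}$.
\end{itemize}
If $k$ is large, only points with $d(\xi,\Gamma)\le Me^{-t}$ can violate these conditions, and they lie in a ball of radius $2M^2e^{-t}$. Since $\Phi^{-1}(w)\subset\Omega(u,U_1,R_1)$, Lemma~\ref{lem:thin}(2) shows that (a) excludes a set of values $r$ of measure at most $\frac14Me^{-t}$. By Lemma~\ref{lem:cover}, condition (b) excludes a set of measure at most
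\[
C_{R_2}(2M^2)^{1/8}e^{k/2}\,(C_{R_2}+4M^2)\,e^{-t-k}.
\]
We fix $k$, independently of $\Gamma$ and $\eta$, so that this is also at most $\frac18Me^{-t}$. The claim follows. Put $O=\{\xi:d(\xi,\Gamma)<r\}$.

\smallskip\noindent\emph{The first cluster.}
We have $O\cap\Phi_t^{-1}(w)=\Gamma$. By (a) and homotopy invariance,
\begin{equation}\label{eq:persist}
\deg(\Phi_s,O\cap\Phi_s^{-1}(w))\ne0.
\end{equation}
By (b), the set $O\cap\Phi_s^{-1}(w)$ is a union of $Me^{-s}$-components of $\Phi_s^{-1}(w)$. One of them, $\Gamma'$, has non-zero degree. It is a cluster by Lemma~\ref{lem:thin}(1).

\smallskip\noindent\emph{The second cluster.}
We now keep $P$ at time $s$ and move $Q$ back to time $s-k_1$, where it varies slowly compared with the size of a cluster. By Lemma~\ref{lem:model}(2) and (b), for every $s'\in[s-k_1,s]$ we have
\begin{equation}\label{eq:shell}
|P(\xi,s)-u|\le\eta,\ \ Q_{U_1}(\xi,s')>0\ \Longrightarrow\ |d(\xi,\Gamma)-r|>2M^2e^{-s}.
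\end{equation}
Write $\bar Q=Q(\cdot,s-k_1)$ and $G=(P(\cdot,s),\bar Q)$. By \eqref{eq:shell}, no preimage of a point of $\{u\}\times\sigma$ meets $\partial O$ during the homotopy $(P(\cdot,s),Q(\cdot,s'))$ from $\Phi_s$ to $G$. We apply homotopy invariance to \eqref{eq:persist}, first moving $s'$ and then moving $v$ along a segment in $\sigma$. This gives
\begin{equation}\label{eq:anyv}
\deg(G,O\cap G^{-1}(u,v^*))\ne0\qquad\text{for every }v^*\in\sigma.
\end{equation}

Fix $\xi'\in\Gamma'$. Choose $v^*\in\sigma$ with barycentric coordinates $v_i^*=a$ for $2\le i\le\ell$, and with $v_1^*\in\{a,2a\}$ satisfying $|v_1^*-\bar Q_{U_1}(\xi')|\ge a/2$. (Here we use $\ell\ge1$.) Define
\begin{align*}
h(\xi)&=\Big(\frac{P(\xi,s)-u}{\eta},\ \Big(\frac{\bar Q_{U_i}(\xi)-v_i^*}{a/5}\Big)_{1\le i\le\ell}\Big)\in\R^m,\\
\Theta&=\{\xi\in O:|h(\xi)|\le1,\ \bar Q_{U_0}(\xi)>0\}.
\end{align*}
We check the hypotheses of Lemma~\ref{lem:detect} at time $s$. The bound on the oscillation of $h$ follows from \eqref{eq:lag}.

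Where $|h|\le1$, the coordinates $\bar Q_{U_1},\dots,\bar Q_{U_\ell}$ are positive and have sum at most $\frac12$. At most $\ell+1$ coordinates of $\bar Q$ are non-zero, so there $\bar Q_{U_0}$ is either $0$ or at least $\frac12$. Together with \eqref{eq:lag} and \eqref{eq:shell}, this shows that $\Theta$ is at distance greater than $M^2e^{-s}$ from the rest of $\{|h|\le1\}$.

Lastly, $\Theta\cap h^{-1}(0)=O\cap G^{-1}(u,v^*)$, and near this set $h$ is the map $G$ read in an affine chart. So the degree is non-zero by \eqref{eq:anyv}.

Lemma~\ref{lem:detect} now gives a cluster $\Gamma''\subset\Theta$ at time $s$. Property (2) follows from the definition of $\Theta$ and Lemma~\ref{lem:model}(1). On $\Gamma''$ we have $|\bar Q_{U_1}-\bar Q_{U_1}(\xi')|\ge\frac a2-\frac a5$, so $d(\xi',\Gamma'')\ge10M^2e^{-s}$ by \eqref{eq:lag}. This gives (3).
\end{proof}

\subsection*{Conclusion of proof}

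\begin{proof}[Proof of Proposition~\ref{prop:comb}]
Let $\Theta_0=\{|h_0|\le1\}$, a compact subset of $V$. For large $t_0$ we have $[\Theta_0]_{3Me^{-t_0}}\subset V$, and Lemma~\ref{lem:detect} applies to $h_0$ by uniform continuity. We obtain a cluster $\Gamma_0\subset\Theta_0$ at time $t_0$, over some point $(u,v)$. Let $U$ be one of its labels.

Given $j$, put $T=t_0+jk$. Apply Lemma~\ref{lem:branch} repeatedly, with $\eta=\eta(T)/j$, to build a binary tree of clusters of depth $j$ with root $\Gamma_0$. The descendants of a cluster at time $s$ lie in its $2Me^{-s}$-neighbourhood, since $e^{-k}\le\frac12$. In particular the construction never leaves $V$. By Lemma~\ref{lem:branch}(3), any two leaves are at distance at least $(9M^2-4M)e^{-T}>C_0e^{-T}$.

Exactly $\binom jn$ leaves are reached by taking the second cluster $n$ times. Pick a point $\xi$ in each. Then $|P(\xi,T)-u|\le\eta(T)$, and $Q_{U'}(\xi,T)>0$ for some $U'$ within $nR_2$ steps of $U$. By Lemma~\ref{lem:model}, the vertex $\gamma(\xi,T)$ lies in $X(u,U,nR_2+R_1)$. These vertices are distinct by \eqref{eq:fibre}, and they lie within $T/\varepsilon$ of $x_0$.
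\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose the inequality fails. Then $\ell=\dim\bdry X-\cork Y$ satisfies $\ell\ge1$ and $\ell\ge\asdim W$. The cover given by Lemma~\ref{lem:count} satisfies the hypotheses of Proposition~\ref{prop:comb}. For all positive integers $L$ and $n$, we deduce that
\[
L^n\le\binom{Ln}{n}\le B^{Cn}g(CLn).
\]
Take $n$-th roots and let $n\to\infty$. Since $g$ is subexponential, we get $L\le B^C$ for every $L$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:Hn} and \ref{cor:groups}]
Necessity follows from Theorem~\ref{thm:main} with $W=T_3^\ell$. The only exception is the case $\ell=0$ of Corollary~\ref{cor:groups}, which is excluded by growth.

For sufficiency, every hyperbolic group $G$ embeds quasi-isometrically in a product of $\dim\bdry G+1$ binary trees \cite{BDS}. In particular $\HH^\ell$ embeds in $T_3^\ell$. Also, $\HH^{1+\sum(m_i-1)}$ embeds quasi-isometrically in $\prod\HH^{m_i}$ \cite{BF}. If $\ell\ge2$, apply this with an extra factor $\HH^\ell$. If $\ell\le1$, the tree is not needed.
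\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:uasdim}]
Suppose that $\uasdim_{\poly(d)}X\le\ell=\dim\bdry X$. Then there is a cover of $r_0$-multiplicity at most $\ell+1$ such that, for each $R$, the sets $U^{[R]}\subset N^R_{2r_0}(U)$ have uniform growth $O(t^d)$. Apply Proposition~\ref{prop:comb} with $Y$ a point and $n=d+1$. This gives $\binom j{d+1}=O(j^d)$, which is absurd.

A rank one symmetric space $X$ is quasi-isometric to a hyperbolic graph with boundary a sphere of dimension $\dim X-1$. Moreover $\uasdim_{\poly(d)}X\le\asdim X=\dim X$ \cite{BL}.
\end{proof}

\section{Monotonicity of rank and corank}\label{sec:rank}

\subsection{Rank}
We use two known results. First, a symmetric space of rank $k$ contains a quasi-isometrically embedded copy of $(\HH^2)^k$, and hence of $T_3^k$ \cite[Theorem 1.1]{BN}. Second, the Hex theorem \cite{Gale} states that if $\{0,\dots,n\}^k$ is coloured with $k$ colours, then two opposite faces are joined by a monochromatic path. Here a step of a \emph{path} may change every coordinate by at most $1$, and we use the same convention in $T_3^k$.

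\begin{proof}[Proof of \eqref{eq:rank}]
By the first result, it suffices to exclude a regular map $(\varphi,\psi,\zeta):T_3^k\to Y\times W\times Z$ with $k>\rk Y+\asdim W$. Write $\varphi(x)=n(x)a(x)\cdot o$. The map $(a,\psi):T_3^k\to A\times W$ is Lipschitz, and $\asdim(A\times W)\le k-1$. So we can colour the vertices of $T_3^k$ with $k$ colours in such a way that the image under $(a,\psi)$ of every monochromatic path has diameter at most some constant $D$.

\smallskip\noindent\emph{Claim.} For each vertex $x$, at most $e^{o(r)}$ vertices $x'\in B(x,2kr)$ are joined to $x$ by a monochromatic path with at most $(2r+1)^k$ steps. The bound is uniform in $x$.

\smallskip
Let $x=x_0,\dots,x_L=x'$ be such a path. Put $g=n(x)a(x)$ and
\[
\nu_i=a(x)^{-1}n(x)^{-1}n(x_i)a(x)\in N.
\]
The point $g\nu_i\cdot o=n(x_i)a(x)\cdot o$ is at uniformly bounded distance from $\varphi(x_i)$. Hence all the elements $\nu_i^{-1}\nu_{i+1}$ lie in a fixed compact neighbourhood $\Sigma$ of the identity in $N$. So $\varphi(x')$ lies at bounded distance from $g\Sigma^{(2r+1)^k}\cdot o$. Since $N$ has polynomial growth, this set is covered by $r^{O(1)}$ unit balls. Moreover, $\psi(x')$ is within $D$ of $\psi(x)$, and $\zeta(x')$ is within $O(r)$ of $\zeta(x)$. The claim follows by regularity.

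\smallskip
In each factor fix a root and two of the branches at the root. In the $i$-th factor choose vertices $p_i^-$ and $p_i^+$ at distance $r$ from the root, one in each branch, uniformly and independently. Each has $2^{r-1}$ possible values. The box $\prod_i[p_i^-,p_i^+]$ is a copy of $\{0,\dots,2r\}^k$. By the Hex theorem, for some $i$ its faces $\{x_i=p_i^-\}$ and $\{x_i=p_i^+\}$ are joined by a simple monochromatic path in the box. Such a path has at most $(2r+1)^k$ steps.

Now fix $i$, and condition on all the choices except $p_i^+$. The face $\{x_i=p_i^-\}$ is then determined, and it has $(2r+1)^{k-1}$ vertices. By the claim, only $e^{o(r)}$ values of $p_i^+$ allow such a path. Summing over $i$ gives $1\le k\,e^{o(r)}2^{1-r}$, which fails for large $r$.
\end{proof}

Corollary~\ref{cor:trees} follows from \eqref{eq:rank} and the embedding of \cite{BN}.

\subsection{Corank}

\begin{proof}[Proof of \eqref{eq:corank}]
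Put $m=\cork S+j$, $c=\cork Y$ and $\ell=\asdim W$, and suppose that $c+\ell<m$. Let $\Omega=S\times T_3^j$, with the trees regarded as geodesic spaces, and let $\gamma$ be a quasi-isometry from $\Omega$ to a graph $X$. Take the cover of $X$ from Lemma~\ref{lem:count} and the map $\Phi:\Omega\to\R^c\times K$ from \S\ref{sec:models}. By Lemmas \ref{lem:count} and \ref{lem:model}, $\gamma$ takes only $e^{o(r)}$ values on the intersection of a fibre of $\Phi$ with a ball of radius $O(r)$.

Write $S=N_SA_S\cdot o$, and fix an embedded cube $I\subset N_S$ of dimension $\cork S$. Choose a one-parameter subgroup $a_r$ of $A_S$ such that conjugation by $a_r$ expands a left-invariant Riemannian metric on $N_S$ by a factor at least $e^{\delta r}$, where $\delta>0$. Let $\omega_r:[0,1]\to T_3$ be a path whose image is a ball of radius $r$. Define
\[
b_r:I\times[0,1]^j\to\Omega,\qquad b_r(n,t_1,\dots,t_j)=(na_r^{-1}\cdot o,\ \omega_r(t_1),\dots,\omega_r(t_j)).
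\]
The image of $b_r$ has diameter $O(r)$.

The map $\Phi\circ b_r$ sends an $m$-cube to a finite polyhedron of dimension less than $m$. Hence one of its fibres contains a continuum $\Lambda$ meeting two opposite faces. To see this, pull back fine open covers of multiplicity at most $m$ and split their members into connected components. Then apply Lebesgue's covering theorem and take a Hausdorff limit.

If these faces belong to a tree coordinate, then $b_r(\Lambda)$ projects onto a ball of radius $r$ in $T_3$. Otherwise, let $\Lambda'$ be the projection of $\Lambda$ to $I$. Then $a_r\Lambda'a_r^{-1}$ is connected and has diameter $\gtrsim e^{\delta r}$, so it contains $\gtrsim e^{\delta r}$ points which are $1$-separated in $N_S$. The orbit map of $N_S$ is proper and equivariant, so each unit ball of $S$ contains the images of boundedly many of these points. In both cases $\gamma$ takes exponentially many values on $b_r(\Lambda)$, a contradiction.
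\end{proof}

\section{Covers of $\HH^d$ by sets of linear growth}\label{sec:linear}

The lower bound in Theorem~\ref{thm:linear} is contained in \cite[Theorem 4]{HMT}. For the upper bound, put $n=d-1\ge2$ and fix $\lambda>0$. We will colour $\HH^d$ with infinitely many colours so that each $\lambda$-ball sees at most $n+1$ of them, and so that the colour classes have uniformly linear growth. We start with a colouring by bounded pieces, and then push each point where $n+2$ pieces meet to infinity along its own ray.

Put $q=4(n+1)$. Choose a multiple $b$ of $q$ so large that $\tau=(\log b)/(n+3)$ exceeds $2\lambda$. Let $G_j=q^{-1}b^{-j}\Z$ and $\varepsilon_j=b^{-j}/(10q)$. We use coordinates $(z,t)\in\R^n\times\R$ for the point of the upper half-space at height $\vartheta e^{-t}$ above $z$. We call $t$ the \emph{time}, and $[j\log b,(j+1)\log b)$ the \emph{$j$-th period}. Choose $\vartheta>0$ so small that every $\lambda$-ball lies in a set $I\times J$, where $J$ is an interval of length $2\lambda$ starting in some period $j$, and $I$ is a closed cube of side less than $\varepsilon_{j+2}$.

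\subsection{The base colouring}
For $j\in\Z$ and $0\le i\le n$, the \emph{family $(j,i)$} consists of the disjoint boxes
\[
b^{-j}\Big(y+\tfrac{4i}q(1,\dots,1)+\big[\tfrac1q,1-\tfrac1q\big]^n\Big),\qquad y\in\Z^n.
\]
For fixed $j$, the $n+1$ families cover $\R^n$, because each coordinate of a point rules out at most one value of $i$. The faces of the family $(j,i)$ lie in hyperplanes with coordinate in $b^{-j}(\Z+\frac{4i\pm1}q)\subset G_j\setminus G_{j-1}$. Distinct families therefore use distinct hyperplanes.

We \emph{paint} the family $(j,i)$ at time $j\log b+i\tau$. The \emph{base colour} of $(z,t)$ is the last box containing $z$ to have been painted by time $t$.

Consider a fixed time in period $j$ and a cube $I$ of side at most $5\varepsilon_j$. Every base colour seen in $I$, apart from the oldest, is a box with a face meeting $I$. Also, $I$ meets at most one box of each painted family, and at most one hyperplane of the grid $G_j$ in each direction. Hence $I$ sees at most $n+1$ base colours. If it sees $n+1$, then it contains a point $p\in G_j^n$ lying on $n$ hyperplanes of painted families. On a cube about $p$ containing $I$, the colouring is invariant under dilations towards $p$, so all $n+1$ colours occur arbitrarily close to $p$. We call such a point a \emph{corner}. A subcube of $B(p,\frac52\varepsilon_j)$ which misses $p$ sees at most $n$ colours.

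\subsection{Tubes}
Suppose that a box $B$ is painted over a corner $p$ during period $j$. The point $p$ lies on no hyperplane used by $B$ or by a later family. So from then on, at each time in each period $j'\ge j$, the base colour is constant on $B(p,5\varepsilon_{j'})$. In particular, $p$ is never a corner again.

From the moment $B$ is painted, we override the base colouring in a \emph{tube} around $p$:
\begin{itemize}
\item if $|z-p|\le r_-(t)$, then $(z,t)$ keeps the \emph{old colour} that $z$ had just before $B$ was painted;
\item if $r_-(t)<|z-p|\le r_+(t)$, then $(z,t)$ has colour $B$.
\end{itemize}
The radii are the same for all tubes. In period $j$, the inner radius $r_-$ drops from $\varepsilon_j$ to $\varepsilon_{j+1}$ at time $j\log b+(n+1)\tau$. The outer radius $r_+$ drops from $2\varepsilon_j$ to $2\varepsilon_{j+1}$ at time $j\log b+(n+2)\tau$. The tubes present in period $j$ have distinct centres in $G_j^n$, so they are disjoint.

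\begin{proof}[Proof of Theorem~\ref{thm:linear}]
Let $I\times J$ contain a $\lambda$-ball, as above. The colouring changes only at times in $\tau\Z$, so it changes at most once during $J$. Also, $I\times J$ meets at most one tube. There are four cases.
\begin{enumerate}
\item It meets a tube and $I$ contains the centre. Then $I$ lies within the inner radius, and only the $n+1$ old colours occur.
\item It meets a tube but $I$ misses the centre, and either it meets the inner part or the tube is created during $J$. Then only $B$ and at most $n$ old colours occur.
\item It meets only the outer part of a tube created before $J$. Then only $B$ and at most two base colours occur, and $3\le n+1$.
\item It meets no tube. Then it sees at most $n+1$ base colours at the start of $J$, and at most one new box. If both bounds were attained, the new box would be painted over a corner in $I$, which would create a tube.
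\end{enumerate}
So the cover by colour classes has $\lambda$-multiplicity at most $n+1=d$.

A box $B$ from period $j$ is a base colour only during periods $j$ and $j+1$, on a set of uniformly bounded diameter. Apart from this, it occurs only in tubes created during these two periods, with centres in $B\cap G_{j+1}^n$. There are boundedly many such tubes, and each lies within a uniform distance of a vertical geodesic ray. Hence every colour class lies in a uniform neighbourhood of boundedly many rays, and the classes have uniformly linear growth.
\end{proof}

\end{document}
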